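# The Intrinsic Geometries of Two-Dimensional Membranes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which intrinsic geometries can be carried by a membrane, the graph of a height function over the whole plane. A smooth Riemannian plane is isometric to a $C^1$ membrane if and only if it is complete and loops surrounding larger and larger regions have lengths tending to infinity. The height can be kept below any prescribed positive function. The same condition decides whether the geometry can be reproduced, with arbitrarily small distortion, by a smooth membrane with zero average curvature. It follows that every complete transient plane with curvature bounded below is a membrane, including the hyperbolic plane itself. Membranes of arbitrarily small height can therefore have an arbitrarily large spectral gap, any spectral dimension greater than one, or a Brownian motion that reaches infinity in finite time.

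*Introduction*— The long-distance physics of a surface is controlled by its Laplace–Beltrami operator. On the flat plane, the time integral of the heat kernel $p(x,y;t)$ diverges and Brownian motion is recurrent [1]. On the hyperbolic plane, the operator has a spectral gap and the heat kernel decays exponentially. This contrast has prompted several studies of disorder in hyperbolic space [2–4]. However, no complete $C^2$ surface in $\mathbf R^3$ has curvature bounded above by a negative constant [5], so it is unclear how much of this physics a material sheet can display.

Shou, Parhizkar, and Galitski [6] constructed a transient "tablecloth manifold": a smooth graph of bounded height whose total curvature vanishes on a sequence of growing disks. The existence of a transient smooth graph goes back to Osserman [7], in the language of conformal type. These works give particular surfaces, and the example of Ref. [6] has polynomial area growth and hence no spectral gap. In another direction, the theorem of Nash and Kuiper [8,9] gives $C^1$ isometric embeddings of the hyperbolic plane in $\mathbf R^3$; see Ref. [10] for an explicit bounded one. Those constructions do not control overhangs, and so do not supply a height function.

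Here we ask which geometries a height function can produce. We give a necessary and sufficient condition, involving only the lengths of loops. To our knowledge both this classification and its special case for the hyperbolic plane are new.

*Geometry on a 2-dimensional membrane*— Let $\eta$ be the Euclidean metric and $\pi:\mathbf R^3\to\mathbf R^2$ the vertical projection. A *membrane* is the graph $\Sigma_h$ of a function $h\in C^1(\mathbf R^2)$, with the metric induced by $\eta$. A *Riemannian plane* $(M,g)$ is a smooth Riemannian manifold diffeomorphic to $\mathbf R^2$.

Fix $o\in M$, and call a loop *enclosing* if it avoids $o$ and has nonzero winding number about $o$. Define the girth at infinity by

$$
\mathcal G(M)=\sup_{K\text{ compact}}\ \inf\{\operatorname{length}(\gamma):\gamma\text{ enclosing},\ \gamma\cap K=\emptyset\}. \tag{1}
$$

We call $M$ *flared* if it is complete and $\mathcal G(M)=\infty$. For example, a plane with metric $dr^2+f(r)^2d\theta^2$, $0\le r<\infty$, is flared exactly when $f(r)\to\infty$.

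**Theorem 1.** *For a Riemannian plane $(M,g)$, the following are equivalent.*

*(a) $M$ is flared.*

*(b) $M$ is bi-Lipschitz equivalent to a membrane with its intrinsic distance.*

*(c) For every continuous $\varepsilon:\mathbf R^2\to(0,\infty)$, there are $h\in C^1(\mathbf R^2)$ with $|h|<\varepsilon$ and a $C^1$ diffeomorphism $X:M\to\Sigma_h$ with $X^*\eta=g$.*

*(d) For all continuous $\varepsilon:\mathbf R^2\to(0,\infty)$ and $\delta:M\to(0,1)$, there are $h\in C^\infty(\mathbf R^2)$ with $|h|<\varepsilon$ and a smooth diffeomorphism $X:M\to\Sigma_h$ with*

$$
(1-\delta)\,g\le X^*\eta\le g, \tag{2}
$$

*such that the total Gaussian curvature of $\Sigma_h$ over the disk $r\le R$ is zero for every integer $R\ge1$.*

The hyperbolic plane is flared, so Efimov's theorem [5] shows that $C^1$ cannot be replaced by $C^2$ in (c), and that the distortion in (d) cannot be removed.

Each of (c) and (d) implies (b). If (b) holds, composing with $\pi$ gives a homeomorphism $\Phi:M\to\mathbf R^2$ with some Lipschitz constant $\Lambda$. It sends Cauchy sequences to Cauchy sequences, so $M$ is complete. An enclosing loop that avoids the compact set $\{|\Phi-\Phi(o)|\le R\}$ has an image that winds around a disk of radius $R$. Its length is therefore at least $2\pi R/\Lambda$, which proves (a).

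The converse has two parts. The first lays the surface flat without stretching or folding it.

**Claim 1.** *If $M$ is flared, there is a smooth diffeomorphism $G:M\to\mathbf R^2$ with $G^*\eta<g$.*

Relations between short loops and Lipschitz maps of nonzero degree on surfaces were studied by Guth [11]. Here the map must also be one-to-one, since a fold would become an overhang. We cut $M$ into annuli along shortest enclosing loops, and build a slowly varying map on each annulus, at first allowing folds. We then regard a fine mesh as a network of springs of limited extension and let it relax. The limits preserve the Lipschitz bound, while the theorem of Tutte and Floater [12,13] shows that the equilibrium has no folds. The proof is in Sec. I of the Supplemental Material.

*Universal tablecloth manifolds*— The second part restores the lost lengths by wrinkling.

**Claim 2.** *If there is a smooth diffeomorphism $G:M\to\mathbf R^2$ with $G^*\eta<g$, then (c) and (d) hold.*

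Claims 1 and 2 complete the proof of Theorem 1.

We use the iteration of Nash and Kuiper [8,9], in the form of convex integration [14], with a wrinkle designed to preserve the height function. Its cross-section is a sine wave added to a line,

$$
y\mapsto (y,\ sy+b\sin y), \tag{3}
$$

traversed at constant speed, with the first axis horizontal. The amplitude $b$ can supply any amount of extra length. However large $b$ is, the Jacobian of the vertical projection drops by at most a factor of three. This uniform bound keeps the tangent planes from becoming vertical, even after infinitely many wrinkles. Details are in Sec. II.

The theorem turns the existence of one transient membrane into a statement about all transient planes.

**Corollary 1.** *Every complete transient Riemannian plane with Gaussian curvature bounded below satisfies (c) and (d).*

The curvature assumption cannot simply be dropped. Both assertions are proved in Sec. III.

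On a $C^1$ membrane, the Laplace–Beltrami operator is defined by the form $\int|\nabla u|^2d\mathrm{Vol}$. The isometry in (c) identifies this form, and the area measure, with those of $M$. The spectrum, heat kernel, and Brownian motion are thus reproduced exactly.

**Corollary 2.** *Below any prescribed positive continuous height bound, there are $C^1$ membranes with each of the following behaviors.*

1. *The membrane is isometric to the hyperbolic plane of any given curvature $-\kappa^2$. Its spectrum is $[\kappa^2/4,\infty)$.*
2. *For any given real $d>1$, the return probability at a point $o$ satisfies $p(o,o;t)\asymp t^{-d/2}$ as $t\to\infty$.*
3. *The spectrum is purely discrete, and Brownian motion reaches infinity in finite time with positive probability.*

*Below the same bound, there are smooth membranes with zero average curvature in the sense of (d) that have an arbitrarily large spectral gap, and ones that have purely discrete spectrum.*

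*Conclusion*— The only intrinsic obstructions to realizing a Riemannian plane as a membrane are incompleteness and loops of bounded length that surround arbitrarily large regions. Small height imposes no further restriction, and zero average curvature costs only an arbitrarily small distortion. In particular, any Schrödinger operator on the hyperbolic plane, with or without disorder, is unitarily equivalent to one on a membrane. We do not prove Anderson delocalization here, but any such result for the continuum hyperbolic plane transfers unchanged.

The price is steep, fine wrinkling. Some steepness is unavoidable, because a membrane of bounded slope is bi-Lipschitz to the flat plane and so is recurrent. Our construction gives no bound on the bending, and it would be interesting to know which geometries survive when one is imposed.

# Supplemental Material

## I. Proof of the flattening in Claim 1

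We first record two lemmas, one to remove folds and one to remove corners. The first rests on the following result.

**Theorem** (Floater [13], extending Tutte [12]). *Let $Q$ be a finite triangulated disk in which no interior edge joins two boundary vertices. Let $F:Q\to\mathbf R^2$ be continuous and affine on triangles, and let it map $\partial Q$ homeomorphically onto the boundary of a convex polygon. Suppose the image of each interior vertex is a convex combination, with positive coefficients, of the images of its neighbors. Then $F$ is a homeomorphism onto the polygon.*

**Lemma 1.** *Let $Q$ be as above, with a number $b_{xy}>0$ assigned to each edge. Let $F_0$ be affine on triangles, map $\partial Q$ homeomorphically onto the boundary of a convex polygon, and satisfy $|F_0(x)-F_0(y)|<b_{xy}$ on every edge. Then some homeomorphism $F$ onto the polygon, affine on triangles, has the same boundary values and satisfies the same bounds.*

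*Proof.* Fix the boundary values. The positions of the interior vertices that satisfy the strict bounds form a nonempty bounded open set. The energy

$$
-\sum_{xy}\log\big(b_{xy}^2-|F(x)-F(y)|^2\big)
$$

tends to $+\infty$ at the boundary of this set, so it has a minimizer $F$. At each interior vertex $x$,

$$
\sum_{y\sim x}\frac{F(y)-F(x)}{b_{xy}^2-|F(x)-F(y)|^2}=0 .
$$

The weights are positive, so Floater's theorem applies. ∎

Injectivity of minimizers of nonlinear energies is also familiar in the continuum; see Ref. [15]. The next lemma is a pointwise form of a known smoothing procedure [16].

**Lemma 2.** *Let $U\subset\mathbf R^2$ be open, and let $\Phi:U\to\mathbf R^2$ be an orientation-preserving homeomorphism onto $\mathbf R^2$, affine on the triangles of a locally finite triangulation. If $|D\Phi|\le\lambda$ almost everywhere, with $\lambda$ continuous and positive, then there is a smooth diffeomorphism $G:U\to\mathbf R^2$ with $|DG|\le7\lambda$.*

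*Proof.* Let $V$ be the vertex set. Take a smooth partition of unity $\{\beta_v\}_{v\in V}$, with $\beta_v$ compactly supported in the open star of $v$. Then $\beta_v=1$ near $v$. For small constants $\kappa_v>0$, put

$$
s(z)=\sum_v\kappa_v|z-v|\beta_v(z),\qquad G_1(z)=\int\Phi(z+s(z)y)\chi(y)\,dy,
$$

where $\chi$ is a smooth probability density on the unit disk. Off $V$, the map $G_1$ is smooth and

$$
DG_1(z)=\int D\Phi(z+s(z)y)\,\big(I+y\otimes\nabla s(z)\big)\chi(y)\,dy .
$$

On a given triangle, $|\nabla s|$ and $s/\operatorname{dist}(\cdot,V)$ tend to zero with the constants $\kappa_v$ of its three vertices. Each smallness requirement below thus imposes only finitely many conditions on each $\kappa_v$.

We require that, for $z\notin V$, the disk $B(z,s(z))$ contain no vertex, meet at most one edge, and satisfy $\lambda\le2\lambda(z)$ throughout. Then $DG_1(z)$ is a convex combination of two values of $D\Phi$ that agree along an edge, plus an error of size at most $2\lambda|\nabla s|$. The two matrices differ by rank at most one, so the determinant is affine, and positive, on the segment between them. For small $\kappa_v$ we obtain

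$$
\det DG_1>0,\qquad |DG_1|\le3\lambda,\qquad |G_1-\Phi|\le1\qquad\text{on }U\setminus V.
$$

Now fix a vertex, and translate so that $v=\Phi(v)=0$. Near $0$, both $\Phi$ and $G_1$ are positively homogeneous, and $|G_1-\Phi|<|\Phi|$ off $0$ if $\kappa_v$ is small. Hence

$$
G_1(re^{i\phi})=rR(\phi)e^{i\psi(\phi)},\qquad R>0,\qquad \psi(\phi+2\pi)=\psi(\phi)+2\pi .
$$

The derivative bounds give $\psi'>0$ and $R,\ |R'|,\ R\psi'\le3\lambda(v)$.

Deform $R$ linearly to the constant $R_0=\min R$, and then deform $\psi$ linearly to $\phi$. All these inequalities persist. We obtain a smooth family of homogeneous maps $H_\tau$, $0\le\tau\le1$, from $G_1$ to $z\mapsto R_0z$. They satisfy $|DH_\tau|\le3\sqrt3\,\lambda(v)$, and their determinants are bounded below by a positive constant.

In a small disk about $0$, replace $G_1$ by $H_{\tau(\log r)}$, where $\tau$ rises from $0$ to $1$ as $r$ decreases. The extra term in the derivative is $O(\sup|\tau'|)$, which can be made arbitrarily small. Doing this in disjoint small disks about all vertices gives a smooth $G$ with $\det DG>0$, $|DG|\le7\lambda$, and $|G-\Phi|\le2$. Thus $G$ is a proper local diffeomorphism to $\mathbf R^2$, and hence a diffeomorphism. ∎

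*Proof of Claim 1.*

**Step 1: a mesh.** By uniformization, $(M,g)=(U,\rho^2|dz|^2)$, where $U$ is the plane or the unit disk. For $z\in U$, let $r_0(z)$ be the supremum of the radii $r\le1$ such that $B(z,r)\subset U$ and $\rho$ varies by at most a factor of two on $B(z,r)$. Set $r_0=0$ outside $U$. This function is 1-Lipschitz and positive on $U$.

Tile $U$ by the maximal closed dyadic squares on which $r_0$ is at least ten times the side length. By maximality, $r_0$ is less than 23 times the side length on each such square. Touching squares therefore have sides within a factor of two. Join the center of each square to all corners of squares on its boundary. This gives a locally finite triangulation by right isosceles triangles, on each of which $\rho$ varies by at most a factor of two.

Let $\ell(xy)$ denote the $g$-length of an edge. The triangles, and those of their barycentric subdivisions, have finitely many shapes. So there is an absolute constant $C_0$ such that any affine map on one of them satisfies

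$$
|F(x)-F(y)|\le c\,\ell(xy)\ \text{ on all edges}\quad\Longrightarrow\quad |dF|_g\le C_0c. \tag{4}
$$

**Step 2: shortest enclosing cycles.** Let $K$ be a closed geodesic ball about $o$. There are enclosing closed edge walks disjoint from $K$. Since $\mathcal G(M)=\infty$, those of length at most a given $L$ all meet a fixed compact set. By completeness they lie in a compact set, so there are finitely many. Hence a shortest one exists. It is a simple cycle, since splitting it at a repeated vertex would leave a shorter enclosing walk. It contains $K$ in its interior.

Put $c_n=2^{-n}$. Choose successively larger balls $K_n$, $n\ge0$, with corresponding shortest cycles $\gamma_n$, such that

$$
L_n:=\operatorname{length}(\gamma_n)\ge16\pi\,2^n
$$

and $K_{n+1}$ contains the $2^n$-neighborhood of the disk bounded by $\gamma_n$. These disks exhaust $M$. Let $A_n$ be the closed annulus between $\gamma_n$ and $\gamma_{n+1}$. It is disjoint from $K_n$.

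We inductively construct homeomorphisms $\theta_n:\gamma_n\to\mathbf R/2\pi\mathbf Z$ that increase counterclockwise, are linear on edges, and increase by at most $c_n\ell(xy)$ on each edge. Take $\theta_0$ proportional to arclength, and suppose $\theta_n$ is given.

**Step 3: cutting the annulus.** Let $d_A$ be the edge-path distance in $A_n$. Let $\sigma$ be a shortest edge path in $A_n$ from $\gamma_n$ to $\gamma_{n+1}$. Its length $D$ is at least $2^n$.

Cut $A_n$ along $\sigma$ to get a triangulated disk $Q$, with edge-path distance $d$. Its bottom side $S_b$ comes from $\gamma_n$, its top side $S_t$ from $\gamma_{n+1}$, and its left and right sides $S_l,S_r$ from $\sigma$. Left to right is counterclockwise. We need two facts.

(i) *An arc of $S_b$ is a shortest path in $Q$ between its endpoints.* Otherwise, replacing it would give an enclosing walk, disjoint from $K_n$, that is shorter than $\gamma_n$.

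(ii) *$W:=d(S_l,S_r)\ge L_n/2$.* Take a path from $S_l$ to $S_r$. Since $\sigma$ is a shortest path in $A_n$, the piece of $\sigma$ between the two endpoints is no longer than this path. Together they form an enclosing walk, whose length is at least $L_n$.

On the vertices of $Q$, define

$$
\tau=\min\{1,\ d_A(\cdot,\gamma_n)/D\}.
$$

This function is $c_n$-Lipschitz for $d$. It equals $0$ on $S_b$ and $1$ on $S_t$, and it increases strictly and identically along $S_l$ and $S_r$.

**Step 4: two angular functions.** Let $\theta_*$ represent the value of $\theta_n$ at the foot of $\sigma$. Define $u=0$ on $S_l$, $u=2\pi$ on $S_r$, and $u=\theta_n-\theta_*\in[0,2\pi]$ on $S_b$.

The function $u$ is $2c_n$-Lipschitz on the vertices of these three sides. For two points of $S_b$, this follows from (i). For points on opposite sides, it follows from (ii). Finally, let $x\in S_b$ and $y\in S_l$, and let $q$ be the bottom left corner. Then

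$$
d(y,q)\le d_A(y,\gamma_n)\le d(x,y),
$$

so $u(x)\le c_nd(x,q)\le2c_nd(x,y)$. The right side is symmetric.

Next, order the vertices of $S_l\cup S_t\cup S_r$ along the boundary, starting from $q$. For $x\in S_t\cup S_r$, let $T_x$ consist of $S_r$ and the vertices of $S_t$ at or after $x$. Define

$$
m(x)=d(S_l,T_x),
$$

and set $m=0$ on $S_l$. Then $m$ is nondecreasing and equals $W$ on $S_r$.

We show that $m$ is 1-Lipschitz. Let $x$ precede $x'$, and let $P$ be an edge path between them, of length $|P|$. We need $m(x')\le m(x)+|P|$. This is immediate if $x\in S_l$ or $x\in S_r$. Otherwise, take a path $P'$ of length $m(x)$ from some $y\in S_l$ to some $y'\in T_x$.

- If $y'\in T_{x'}$, then $m(x')\le m(x)$.
- If $y'\notin T_{x'}$, the points $y,x,y',x'$ occur in this order on $\partial Q$, possibly with $y'=x$. As $Q$ is a disk, $P$ and $P'$ share a vertex. Following $P'$ to that vertex and then $P$ to $x'$ gives $m(x')\le m(x)+|P|$.

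By (ii), the function $2\pi m/W$ has Lipschitz constant at most $4\pi/L_n\le c_{n+1}/2$. Take any function $v'$ that equals $0$ on $S_l$, equals $2\pi$ on $S_r$, and increases strictly along $S_t$. For small $\mu>0$,

$$
v=(1-\mu)\,2\pi m/W+\mu v'
$$

is $c_{n+1}$-Lipschitz and strictly increasing along $S_t$. Set $\theta_{n+1}=\theta_*+v$ on $\gamma_{n+1}$. This completes the induction.

**Step 5: removing folds.** Extend $u$ and $v$ to all vertices of $Q$, with the same Lipschitz constants and with values in $[0,2\pi]$. For $u$, take $\min\{2\pi,\min_y[u(y)+2c_nd(\cdot,y)]\}$, and similarly for $v$. On vertices, put

$$
F_0=\big(n+\tau,\ \theta_*+(1-\tau)u+\tau v\big),
$$

and extend affinely over the triangles. This maps $\partial Q$ homeomorphically onto the boundary of the rectangle $[n,n+1]\times[\theta_*,\theta_*+2\pi]$.

Along an edge, the two coordinates change by at most $c_n\ell$ and $(2+2\pi)c_n\ell$. Equation (4) therefore gives $|dF_0|_g\le10C_0c_n$.

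Subdivide $Q$ barycentrically, so that no interior edge joins two boundary vertices. Apply Lemma 1 with $b_{xy}=20C_0c_n\ell(xy)$. Using Eq. (4) again, we obtain a homeomorphism $F$ onto the rectangle, with unchanged boundary values and

$$
|dF|_g\le20C_0^2\,2^{-n}. \tag{5}
$$

**Step 6: assembling the map.** The boundary values match across each cut, modulo $2\pi$, and across each $\gamma_n$. So these maps form a piecewise affine homeomorphism $F$ from the closed exterior of $\gamma_0$ onto $[0,\infty)\times\mathbf R/2\pi\mathbf Z$.

Choose a piecewise affine homeomorphism $\Pi$ from this half-cylinder onto the closed exterior of $[-1,1]^2$, with $\Pi(t+1,\theta)=2\Pi(t,\theta)$. It suffices to define $\Pi$ on $0\le t\le1$, by cutting a square annulus into triangles. Since $|D\Pi|=O(2^n)$ for $n\le t\le n+1$, Eq. (5) shows that $|d(\Pi\circ F)|_g$ is bounded.

The piecewise linear Schoenflies theorem [17] extends $\Pi\circ F$ over the disk inside $\gamma_0$. After a reflection if necessary, we have an orientation-preserving piecewise affine homeomorphism $\Phi:U\to\mathbf R^2$ with $|D\Phi|\le\Lambda\rho$ for some constant $\Lambda$. Apply Lemma 2 with $\lambda=\Lambda\rho$, and divide the resulting map by $8\Lambda$. ∎

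## II. Corrugation details and proof of Claim 2

Orient $M$ by $G$. All norms are operator norms with respect to $g$ and $\eta$. For a linear map $L:T_xM\to\mathbf R^3$, let $J(L)$ be the determinant of $\pi\circ L$ in positively oriented orthonormal frames. If $|L|,|L'|\le1$, then

$$
|J(L)-J(L')|\le2|L-L'|. \tag{6}
$$

**Lemma 3** (one wrinkle). *There is a continuous nonincreasing function $C:(0,1]\to[1,\infty)$ with the following property. Let $X:M\to\mathbf R^3$ be smooth with $J(dX)>0$. Let $\xi$ be a smooth function with $d\xi$ nowhere zero, and let $a\in C_c^\infty(M)$ satisfy $X^*\eta+a^2d\xi^2\le g$. Then for large $N$ there are smooth maps $X_N$, equal to $X$ outside $\operatorname{supp}a$, such that, uniformly on $M$,*

$$
X_N=X+O(1/N),\qquad X_N^*\eta=X^*\eta+a^2d\xi^2+O(1/N),
$$

$$
J(dX_N)\ge J(dX)/3,\qquad |dX_N-dX|\le C(J(dX))\,|a\,d\xi|+O(1/N).
$$

*Proof.* The mean length element of the curve (3) is

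$$
\Lambda(s,b)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+(s+b\cos y)^2}\,dy .
$$

It is smooth and even in $b$, and $\partial_b^2\Lambda>0$. Hence $\Lambda^2-(1+s^2)=b^2k(s,b)$, with $k$ smooth and positive. The function $b\mapsto b\sqrt{k(s,b)}$ has positive derivative and maps onto $\mathbf R$, so its inverse $B(s,\cdot)$ is jointly smooth.

We also have $\Lambda\ge\sqrt{1+s^2}$. Pairing $y$ with $y+\pi$ in the integral gives $\Lambda\ge2|b|/\pi$. Consequently,

$$
\sqrt{1+(s+b\cos y)^2}\le\sqrt{1+s^2}+|b|\le(1+\pi/2)\Lambda. \tag{7}
$$

Write $L=dX$. Take the positively oriented frame $(V,W)$ determined by

$$
d\xi(V)=0,\qquad |LV|=1,\qquad d\xi(W)=1,\qquad LW\perp LV .
$$

Let $e=LV$, and let $e_3$ be the vertical unit vector. Since $J(L)>0$, the vector $e$ is not vertical. Put

$$
n_1=\frac{e_3\times e}{|e_3\times e|},\qquad n_2=e\times n_1 .
$$

For any $w\in\mathbf R^3$,

$$
\det(\pi e,\pi w)=|e_3\times e|\;n_1\cdot w. \tag{8}
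$$

Thus $LW=p(n_1+sn_2)$ for smooth functions $p>0$ and $s$. Set $b=B(s,a/p)$, so that $p^2\Lambda^2=|LW|^2+a^2$.

At each $x\in M$, define $y(t)$ by

$$
y(0)=0,\qquad y'=\frac{\Lambda}{\sqrt{1+(s+b\cos y)^2}} .
$$

The definition of $\Lambda$ gives $y(t+2\pi)=y(t)+2\pi$. The function

$$
\Gamma(x,t)=p\big[(y(t)-t)(n_1+sn_2)+b\sin y(t)\,n_2\big]
$$

is therefore smooth and $2\pi$-periodic in $t$. It vanishes where $a=0$. Define

$$
X_N(x)=X(x)+N^{-1}\Gamma(x,N\xi(x)).
$$

Then $dX_N=L_t+O(1/N)$, where $L_t=L+\partial_t\Gamma\otimes d\xi$ is evaluated at $t=N\xi(x)$. We have

$$
L_tV=e,\qquad L_tW=py'\,[\,n_1+(s+b\cos y)n_2\,].
$$

The second vector is orthogonal to $e$ and has length $p\Lambda$. Hence $L_t^*\eta=X^*\eta+a^2d\xi^2$.

By Eqs. (7) and (8), $J(L_t)=y'J(L)\ge J(L)/(1+\pi/2)$. Since $1+\pi/2<3$, the Jacobian bound holds for large $N$.

Finally, $L_t-L$ is a smooth function of the pointwise data $(L,d\xi,a,t)$, and it vanishes at $a=0$. It is unchanged by $(d\xi,a)\mapsto(c\,d\xi,a/c)$ for $c>0$, so we may take $|d\xi|=1$ at the point considered. For $j>0$, the conditions $|L|\le1$, $J(L)\ge j$, $|a|\le1$, $t\in\mathbf R/2\pi\mathbf Z$ then define a compact set. On it, $|L_t-L|\le C(j)|a|$. Enlarging $C$ makes it continuous, nonincreasing, and at least one. ∎

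**Lemma 4** (one stage). *Let $X$ be smooth, with $J(dX)>0$ and $D:=g-X^*\eta>0$. For any positive continuous functions $\delta,\zeta$ on $M$, there is a smooth $X'$ with*

$$
0<g-X'^*\eta\le\delta g,\qquad |X'-X|\le\zeta,
$$

$$
J(dX')\ge3^{-9}J(dX),\qquad |dX'-dX|\le18\,C\big(3^{-9}J(dX)\big)|D|^{1/2}.
$$

*Proof.* Use global coordinates on $M$. At any point, $D$ is a positive combination of the squares of three linear forms, and these squares can be chosen to form a basis of the quadratic forms. The same three forms work nearby, with smooth positive coefficients.

Refine these neighborhoods to a locally finite cover by relatively compact open sets, with each point in at most three sets. This is possible in dimension two. Take a subordinate smooth partition $\sum\psi_k^2=1$, and a smooth function $\mu$ with $0<\mu<\min\{1,\delta\}/2$. We obtain a locally finite sum

$$
(1-\mu)D=\sum_ja_j^2d\xi_j^2,\qquad a_j\in C_c^\infty(M),
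$$

in which each point lies in at most nine supports.

Apply Lemma 3 to the terms in succession. At each step, take $N$ so large that the displacement is at most $\zeta/9$, the metric error lies between $\pm\mu D/18$, and the error in the derivative bound is at most $|D|^{1/2}$. After step $j$, the remaining metric defect is at least

$$
\tfrac12\mu D+\sum_{i>j}a_i^2d\xi_i^2,
$$

so the next step is permitted.

On each compact set the maps eventually stop changing, which defines a smooth $X'$. Its defect lies between $\mu D/2$ and $3\mu D/2\le\delta g$. Each point is affected at most nine times, and $|a_jd\xi_j|\le|D|^{1/2}$. This gives the other three bounds. ∎

*Proof of Claim 2.* Start with $X_0=(G,0)$, and put

$$
\zeta(x)=\tfrac12\min\Big\{1,\ \min_{|w-G(x)|\le1}\varepsilon(w)\Big\}.
$$

Suppose a $C^1$ map $X$ has $J(dX)>0$ and $|X-X_0|\le\zeta$. Then $\pi\circ X$ is a local diffeomorphism within bounded distance of $G$. It is proper, and hence a diffeomorphism onto $\mathbf R^2$. So $X$ parametrizes a membrane $\Sigma_h$, where $h$ is as smooth as $X$ and $|h|\le\varepsilon/2$.

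**Part (c).** Put $j_k=3^{-9k}J(dX_0)$. For $k\ge1$, choose positive continuous functions $\delta_k\le2^{-k}$ such that

$$
18\,C(j_{k+1})\,\delta_k^{1/2}\le2^{-k-2}j_1 .
$$

These choices are made before any wrinkles are added. Obtain $X_k$ from $X_{k-1}$ by Lemma 4, with tolerances $\delta_k$ and $2^{-k}\zeta$. Then $J(dX_k)\ge j_k$, and

$$
|dX_{k+1}-dX_k|\le2^{-k-2}j_1\qquad(k\ge1).
$$

The sequence converges in $C^1$ to a map $X$ with $X^*\eta=g$ and $|X-X_0|\le\zeta$. Moreover, $|dX-dX_1|\le j_1/4$. Equation (6) gives $J(dX)\ge j_1/2>0$, which proves (c).

**Part (d).** One application of Lemma 4 to $X_0$, with tolerances $\delta/2$ and $\zeta$, gives a smooth membrane satisfying $|h|<\varepsilon$ and both inequalities in Eq. (2) strictly. These inequalities persist under changes of $h$ that are sufficiently $C^1$-small on each annulus $|r-R|\le1/3$, for integers $R\ge1$, and vanish elsewhere. We use such changes to cancel the total curvature.

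The curvature form of a graph is

$$
K\,d\mathrm{Vol}=(\nabla h)^*\Omega,\qquad \Omega=\frac{dq_1\wedge dq_2}{(1+|q|^2)^{3/2}} .
$$

Write $\Omega=d\omega$ on the $q$-plane. By Stokes' theorem, the total curvature over $r\le R$ is

$$
I_R(h)=\oint_{r=R}(\nabla h)^*\omega .
$$

It depends only on $\nabla h$ along that circle, so each $R$ can be treated separately.

Let $\chi$ be a smooth cutoff supported in $(-1,1)$ and equal to one near $0$. For an integer $N\ge3$ and parameters $\alpha>0$ and $c\in[-\alpha,\alpha]$, put

$$
\varphi_c=N^{-1}\chi(u)\,(cu-R\alpha)\cos N\theta,\qquad u=N(r-R).
$$

Its $C^1$ norm is at most a constant depending on $R$ times $\alpha$, uniformly in $N$. Fix $\alpha$ small enough to preserve the strict inequalities.

On $r=R$, we have $\nabla(h+\varphi_c)=Z(\theta,N\theta)$, where

$$
Z(\theta,t)=\nabla h(R,\theta)+c\cos t\;e_r+\alpha\sin t\;e_\theta .
$$

Averaging over the fast variable gives

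$$
\lim_{N\to\infty}\frac{I_R(h+\varphi_c)}{N}=\frac1{2\pi}\int_0^{2\pi}\Big(\oint_{t\mapsto Z(\theta,t)}\omega\Big)\,d\theta .
$$

The inner integral is the signed $\Omega$-area of an ellipse, and has the sign of $c$. For large $N$, the total curvature is therefore positive at $c=\alpha$ and negative at $c=-\alpha$. By continuity it vanishes for some intermediate $c$. Making this change for every integer $R\ge1$ proves (d). ∎

## III. Transient planes and examples

We use the following criterion [1, Theorem 5.1]. A manifold is transient if and only if some compact set $K$ has positive capacity. The capacity is the infimum of $\int|\nabla\phi|^2d\mathrm{Vol}$ over compactly supported Lipschitz functions equal to one on $K$.

*Proof of Corollary 1.* Suppose $M$ is complete, has curvature bounded below, and is not flared. Then there are enclosing loops $\gamma_k$, of length at most some $L$, that leave every compact set. Pass to a subsequence whose unit neighborhoods are disjoint. Each neighborhood lies in a ball of radius $L+1$. By Bishop's comparison theorem, their areas are bounded by a constant $A$.

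Let $\Omega_k$ be the component of $M\setminus\gamma_k$ containing $o$. It is relatively compact, because the winding number is nonzero on it. Set

$$
\phi_k=\max\{0,\ 1-\operatorname{dist}(\cdot,\Omega_k)\}.
$$

For any given compact $K$, these functions equal one on $K$ when $k$ is large. Their gradients have norm at most one and are carried by the disjoint neighborhoods. The average of $n$ of them thus has energy at most $A/n$. Every compact set has zero capacity, so $M$ is recurrent.

A transient $M$ must therefore be flared, and Theorem 1 applies. ∎

The examples below have metric $dr^2+f(r)^2d\theta^2$, with $f$ smooth, positive for $r>0$, and equal to $r$ near zero unless stated otherwise. An enclosing loop outside $r\le R$ has length at least $2\pi\inf_{r>R}f$, while each circle has length $2\pi f(r)$. So the plane is flared exactly when $f\to\infty$. It is transient exactly when $\int_1^\infty dr/f<\infty$ [1].

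*Example* 1 (A transient plane that is not a membrane). Take $f=r^2$ for large $r$, except on a sequence of intervals going to infinity whose lengths are summable. On each interval, let $f$ dip to a minimum value of $1$. The plane is complete and transient, but $\mathcal G(M)<\infty$. By Theorem 1, it is not even bi-Lipschitz to a membrane.

The next three examples prove Corollary 2.

*Example* 2 (Spectral gap). Taking $f=\kappa^{-1}\sinh\kappa r$ for all $r$ gives the hyperbolic plane, and (c) gives item 1.

For the smooth version, use (d) with constant $\delta$. Under Eq. (2), Dirichlet integrals change by a factor between $(1-\delta)^{1/2}$ and $(1-\delta)^{-1/2}$. The area element changes by a factor between $1-\delta$ and $1$. The bottom of the spectrum of the smooth membrane thus satisfies

$$
\lambda_0\ge(1-\delta)^{1/2}\kappa^2/4 .
$$

Here $\kappa$ is arbitrary and independent of the height bound. The spectral theorem also gives $p(x,x;t)\le p(x,x;1)e^{-\lambda_0(t-1)}$ for $t\ge1$.

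*Example* 3 (Spectral dimension). Let $f$ be increasing and equal to $r^{d-1}$ for large $r$, where $d>1$. The heat kernel from the pole is radial, so it equals the heat kernel of the half-line with measure $2\pi f\,dr$. This measure is doubling.

The Poincaré inequality also holds. Since $f$ is increasing, the Cauchy–Schwarz inequality gives

$$
\int_a^b|u-u(b)|^2f\,dr\le(b-a)^2\int_a^b|u'|^2f\,dr .
$$

Doubling and the Poincaré inequality imply that the on-diagonal heat kernel is comparable to the inverse measure of the ball of radius $\sqrt t$ [18]. Hence $p(o,o;t)\asymp t^{-d/2}$ for $t\ge1$, and (c) gives item 2.

*Example* 4 (Discrete spectrum and escape in finite time). Let $f=e^{r^3}$ for large $r$, so that $\Delta r=3r^2$ there. For large $R$ and smooth $u$ compactly supported in $r>R$,

$$
3R^2\|u\|_2^2\le\int u^2\,\Delta r\,d\mathrm{Vol}\le2\|u\|_2\|\nabla u\|_2 .
$$

The bottom of the spectrum outside a ball therefore tends to infinity with its radius. The decomposition principle [19] shows that the essential spectrum is empty. By the min–max principle and the comparison in Example 2, the smooth membrane given by (d) has discrete spectrum as well.

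A rotationally symmetric plane is stochastically incomplete exactly when

$$
\int^\infty\frac{1}{f(r)}\int_0^rf(s)\,ds\,dr<\infty
$$

[1, Proposition 3.2]. Here the outer integrand is asymptotic to $1/(3r^2)$, so the integral converges. Part (c) now gives item 3.
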